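\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\pa{\partial}
\def\Lie{\mathcal L}
\def\U{\mathcal U}
\def\T{\mathcal T}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\bb{\mathbf b}
\def\eps{\varepsilon}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}

\title{Growing modes for rotating relativistic stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the 1970's Chandrasekhar, Friedman and Schutz predicted that gravitational radiation destabilizes every rotating perfect fluid star. We prove this for uniformly rotating barotropic gaseous stars. For each sufficiently large azimuthal number, the full linearized Einstein-Euler system has an exponentially growing mode of finite energy which is not pure gauge. Neither the rotation nor the gravitational field is assumed to be small. We also prove that a static star of arbitrary central redshift can be set into slow uniform rotation. Consequently every point of the mass-radius curve, including those that are radially stable by the turning point principle, is a limit of equilibria with infinitely many growing modes.
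\end{abstract}

\tableofcontents

\section{Introduction}

The main result of this paper is that every uniformly rotating gaseous star in general relativity has infinitely many exponentially growing modes, see Theorem~\ref{T:CFS}. The effect was discovered by Chandrasekhar~\cite{Ch} for Maclaurin spheroids. Friedman and Schutz~\cite{FrSc,Fr} argued that it occurs at any nonzero rate of rotation, and it is known as the \emph{CFS instability}. A wave which runs backwards relative to the fluid, but forwards as seen from infinity, has negative energy. If it emits gravitational waves, it should therefore grow.

For static stars and radial perturbations, Had\v zi\'c and Lin~\cite{HaLi}, building on~\cite{HaLiRe}, proved the turning point principle of Zel'dovich and Wheeler: the number of growing modes is finite and is determined by the mass-radius curve. Our second result, Theorem~\ref{T:EX}, constructs rotating stars near every point of that curve. Together the two theorems show that no such count survives rotation, however slow, once perturbations without symmetry are allowed.

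The unknowns are a Lorentzian metric $g$ on $\R^{1+3}$, the density $\rho$, and the unit timelike velocity $u$. The pressure is $p=P(\rho)$, where
\begin{enumerate}
\item[(P1)] $P\in C^1([0,\infty))$, $P(0)=0$, and $P'>0$ on $(0,\infty)$;
\item[(P2)] for some $1<\gamma<2$, $\rho^{1-\gamma}P'(\rho)$ has a finite positive limit as $\rho\to0$.
\end{enumerate}
All equations of state in~\cite{HaLi} are included. We regard $\rho$ and $p$ as functions of
\[
y=\int_0^\rho\frac{P'(s)}{s+P(s)}\,ds,
\]
extended by zero to $y\le0$, and put $\nu=e^{-2y}(\rho+p)$ and $\alpha=\frac1{\gamma-1}>1$. Then $\rho,\nu\in C^1$, $p'=\rho+p$, and for some $c_0>0$
\begin{equation}\label{E:EOS}
\rho\sim\nu\sim c_0y^\alpha,\qquad \rho'\sim\nu'\sim\alpha c_0y^{\alpha-1}\qquad\text{as }y\to0^+.
\end{equation}
The one-form $v_a=e^yu_a$ determines both $y$ and $u$. The Einstein-Euler system reads
\begin{equation}\label{E:EE}
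G_{ab}=8\pi T_{ab},\qquad \pa_a(\sqrt{-g}\,\nu v^a)=0,\qquad v^a(dv)_{ab}=0\ \text{ where }y>0,
\end{equation}
with $T_{ab}=\nu v_av_b+pg_{ab}$.

Let $r=|x|$ and $\Phi=x^1\pa_2-x^2\pa_1=\pa_\phi$. We call a tensor field \emph{circular} if it is invariant under time translations, under the rotations generated by $\Phi$, and under the reflection $(t,x^2)\mapsto(-t,-x^2)$.

\begin{definition}[Uniformly rotating star]\label{D:STAR}
A uniformly rotating star with angular velocity $\Omega$ consists of a circular $C^2$ Lorentzian metric $g$ with spacelike slices $\{t=\mathrm{const}\}$, and a nonempty, bounded, rotation invariant open set $D\subset\R^3$ with connected exterior $D^e=\R^3\setminus\overline D$, such that:
\begin{enumerate}
\item[(S1)] $g$ is smooth over $D^e$. For some $\tau>0$ and all $j\ge0$ we have $\pa^j(g-g_M)=O(r^{-\tau-j})$ as $r\to\infty$, where $g_M$ is the Minkowski metric.
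\item[(S2)] $K=\pa_t+\Omega\Phi$ is timelike over a neighbourhood $\U$ of $\overline D$. With $V=\sqrt{-g(K,K)}$ and a constant $V_*>0$, the function $y=\log(V_*/V)$ satisfies $D=\{x\in\U:y>0\}$ and $dy\ne0$ on $\pa D$.
\item[(S3)] The Einstein equations hold with this $y$ and $u=K/V$ over $D$, and with $T=0$ elsewhere.
\end{enumerate}
\end{definition}

The relation $e^yV=V_*$ is the integrated Euler equation. Indeed $v(K)=-V_*$, so $\iota_Kdv=0$, and the two fluid equations in~\eqref{E:EE} hold automatically. The condition $dy\neq0$ is the physical vacuum condition; it says that the star is not shedding mass. Ergoregions and toroidal stars are allowed. By circularity
\begin{equation}\label{E:METRIC}
g=-N^2dt^2+\bar g_{ij}(dx^i-w\Phi^idt)(dx^j-w\Phi^jdt),
\end{equation}
where the frame dragging $w$ is $C^1$, smooth over $D^e$, and $O(r^{-1-\tau})$. Over $\U$ we write $\hat g_{ij}=g_{ij}+u_iu_j$ for the spatial metric of the corotating observers.

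We denote linearized quantities by dots, and put
\[
h=\dot g,\qquad \bb_a=\dot v_a-h_{ab}v^b,\qquad\text{so that}\qquad \dot y=\tfrac12h(u,u)-e^{-y}\dot v(u).
\]
The linearization of~\eqref{E:EE} is
\begin{align}
&\dot G=8\pi\dot T,\qquad \pa_a(\sqrt{-g}\,\nu v^a)^{\textstyle\cdot}=0&&\text{on }\R^{1+3},\label{E:L1}\\
&v^a(d\dot v)_{ab}+\bb^a(dv)_{ab}=0&&\text{on }\R\times D.\label{E:L2}
\end{align}
These equations are meant in the sense of distributions, with the matter terms extended by zero. Since~\eqref{E:L1} holds across $\pa D$, it contains the free boundary conditions.

\begin{definition}[Modes]\label{D:MODE}
A field has frequency $\omega\in\mathbb C$ and azimuthal number $m\in\mathbb Z$ if the Lie derivatives $\Lie_{\pa_t}$ and $\Lie_\Phi$ act on it as $-i\omega$ and $im$. A \emph{mode} is a solution $(h,\dot v)$ of~\eqref{E:L1}--\eqref{E:L2} of this type which has finite energy: at $t=0$,
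\[
h\in H^1(\R^3),\qquad \int_D\big(\rho'|\dot y|^2+\nu|\dot v|^2\big)\,dx<\infty.
\]
It is \emph{growing} if $\Im\omega>0$. We say that $h$ is \emph{pure gauge outside the star} if $h=\Lie_Xg$ on $\R\times D^e$ for some vector field $X$, with no condition on its regularity or growth.
\end{definition}

After reversing time if necessary, a rotating star has $\Omega>0$. Define $s_*>0$ by
\begin{equation}\label{E:SSTAR}
s_*^2=V_*^2\min_{\pa D}\frac{|\nabla y|_{\hat g}}{|\Phi|_{\hat g}}.
\end{equation}

\begin{theorem}[CFS instability]\label{T:CFS}
Assume (P1)--(P2) and consider any uniformly rotating star with $\Omega>0$. There are $m_0,c>0$ such that for every integer $m\ge m_0$ there is a growing mode with azimuthal number $m$ which is not pure gauge outside the star. Its frequency satisfies
\[
0<\Im\omega_m\le e^{-cm},\qquad \Re\omega_m=m\Omega-(s_*+o(1))\sqrt m\quad\text{as }m\to\infty.
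\]
\end{theorem}

Static spherically symmetric stars are parametrized by the central redshift parameter $\kappa=y(0)$. Under the assumptions of~\cite{HaLi} there is one of finite radius for every $\kappa>0$, see~\cite{RaRe}.

\begin{theorem}[Slowly rotating stars]\label{T:EX}
Assume (P1)--(P2) and let $g_\kappa$ be a static spherically symmetric star of finite radius with $y(0)=\kappa$, written in isotropic coordinates. For every sufficiently small $|\Omega|$ there is a uniformly rotating star $g_{\kappa,\Omega}$ with angular velocity $\Omega$, the same equation of state, and $y(0)=\kappa$. Moreover $g_{\kappa,\Omega}\to g_\kappa$ in $C^1$ as $\Omega\to0$.
\end{theorem}

\begin{corollary}
Every static star on the mass-radius curve of~\cite{HaLi} is a limit of stationary solutions of the Einstein-Euler system, each of which has infinitely many growing modes.
\end{corollary}

\begin{remark}
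Theorem~\ref{T:CFS} is a linear statement about a perfect fluid, and it gives no lower bound on the growth rates. Viscosity is expected to damp the modes with large $m$~\cite{LiHi}. We do not treat differential rotation, nor the $r$-modes of~\cite{An,FrMo}.
\end{remark}

Friedman~\cite{Fr} constructed initial data with large $m$ and negative canonical energy. Radiation can only lower this energy, so the perturbation cannot settle down to a stationary state; Green, Schiffrin and Wald~\cite{GrScWa} give a careful account. This argument does not exclude a bounded oscillation which never radiates, and it does not produce a growing mode. Growth times for Maclaurin spheroids were computed by Comins~\cite{Co} in the radiation reaction approximation, and modes of rapidly rotating relativistic stars have recently been computed numerically by Gao and Shibata~\cite{GaSh}. To our knowledge Theorem~\ref{T:CFS} is the first proof that the Einstein-Euler system has such growing modes.

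Moschidis~\cite{Mo} proved a different instability predicted by Friedman, for scalar waves on spacetimes with an ergoregion and no horizon. Turning point criteria for rotating stars concern axisymmetric perturbations; see Friedman, Ipser and Sorkin~\cite{FrIpSo}, and~\cite{LiWa,ChLiWa} for theorems in Newtonian gravity.

Rotating relativistic stars were constructed near the Newtonian limit by Heilig~\cite{He} and Makino~\cite{Ma}. In strong fields there is Hartle's expansion in $\Omega$~\cite{Ha}, whose first two orders were put on a rigorous footing by Mars, Reina and Vera~\cite{MaReVe}. Theorem~\ref{T:EX} provides exact solutions in that regime.

We now describe the proof of Theorem~\ref{T:CFS}. The operator governing the fluid has eigenvalues near $m\Omega-s_*\sqrt m$, which correspond to counter-rotating surface waves and have negative Krein signature. In a suitable elliptic gauge, the gravitational field has positive signature at these frequencies, even in an ergoregion. A homotopy argument then shows that coupling the two leaves a mode of finite energy with $\Im\omega\ge0$. This mechanism is familiar from Pontryagin's theorem and from the theory of embedded eigenvalues of negative energy~\cite{Po,CuPeVo,LiZe}. We use it locally in frequency, so no finiteness of the total Morse index is needed.

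It remains to exclude $\Im\omega=0$. The radiation reaching infinity is expected to be exponentially small in $m$, and we do not compute it. Instead we show that a mode with real frequency is pure gauge all the way down to the stellar surface. This is impossible, because a surface wave generates a nonzero tidal field just outside the star.

\medskip\noindent
{\bf Plan of the paper.} In Section~\ref{S:SPEC} we write the mode problem as a Hermitian system, analyze its gravitational and fluid parts (Lemmas~\ref{L:GRAV} and~\ref{L:FLUID}), and prove unique continuation modulo gauge (Lemma~\ref{L:VAC}). Theorem~\ref{T:CFS} is proved in Section~\ref{S:PROOF}. Section~\ref{S:EX} contains the proof of Theorem~\ref{T:EX}.

\section{Spectral analysis}\label{S:SPEC}

In Sections~\ref{S:SPEC} and~\ref{S:PROOF} a star with $\Omega>0$ is fixed, $m$ is a large integer, and the constants $c,C>0$ do not depend on $m$. We take $\U$ bounded and rotation invariant, with $K$ timelike over $\overline\U$. We fix a rotation invariant $\chi\in C_c^\infty(\U)$ which equals $1$ near $\overline D$. Frequencies are written as
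\[
\omega=m\Omega+\sigma,\qquad\sigma=\sqrt m\,z,\qquad z\in\mathcal O:=\{|z+s_*|<s_*/2\}.
\]
A field of frequency $\omega$ is identified with its Cartesian components at $t=0$.

The following inequality is classical~\cite{Ha,HaWi}.

\begin{lemma}\label{L:DRAG}
We have $w\le\Omega$ everywhere.
\end{lemma}

\begin{proof}
The $\Phi$-component of the momentum constraint for~\eqref{E:METRIC} is
\begin{equation}\label{E:TWIST}
\dv_{\bar g}\big(N^{-1}|\Phi|_{\bar g}^2\nabla w\big)=16\pi(\rho+p)NV^{-2}|\Phi|_{\bar g}^2\,(w-\Omega).
\end{equation}
Test it with the compactly supported function $(w-\Omega)_+$.
\end{proof}

\noindent{\bf Function spaces.} Put $\|f\|_s=\|(m^2-\Delta)^{s/2}f\|_{L^2(\R^3)}$ and $\|f\|_{1,O}^2=\int_O(|\nabla f|^2+m^2|f|^2)\,dx$, and let $\langle\cdot,\cdot\rangle$ be the Euclidean $L^2$ pairing. Let $H_m$ be the space of symmetric spacetime tensors in $H^1(\R^3)$ with azimuthal number $m$. Its dual consists of the tensors in $H^{-1}$ with the same azimuthal number. Let $F_m$ be the Hilbert space of $\theta\in H^1_{\rm loc}(D)$ with $\Phi\theta=im\theta$ and
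\[
\|\theta\|^2=(\theta,\theta):=\int_D\nu|\nabla\theta|_{\hat g}^2\,d\mu<\infty,\qquad d\mu=\sqrt{-g}\,dx.
\]
Pointwise $m|\theta|\le C|\nabla\theta|$. Since $\alpha>1$ and $y$ is comparable to the distance to $\pa D$, Hardy's inequality gives
\begin{equation}\label{E:HARDY}
\int_D\big(y^{\alpha-2}+my^{\alpha-1}+m^2y^\alpha\big)|\theta|^2\,dx\le C\|\theta\|^2.
\end{equation}
In particular the smooth functions with compact support in $D$ are dense in $F_m$. For the surface layer $S_\beta=\{x\in D:\beta\le my\le\beta^{-1}\}$, where $0<\beta<1$, the outer two terms of~\eqref{E:HARDY} give
\begin{equation}\label{E:LAYER}
m\int_{D\setminus S_\beta}y^{\alpha-1}|\theta|^2\,dx\le C\beta\|\theta\|^2.
\end{equation}
We define a nonnegative operator $\T$ on $F_m$, bounded uniformly in $m$, by
\[
(\T\theta,\theta_1)=mV_*^{-2}\int_D\rho'\,\theta\bar\theta_1\,d\mu.
\]

\noindent{\bf The Hermitian formulation.} The first two equations of~\eqref{E:EE} are the Euler-Lagrange equations of
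\[
\mathscr L=\frac{\sqrt{-g}}{16\pi}g^{ab}\big(\Gamma^c_{ad}\Gamma^d_{bc}-\Gamma^c_{ab}\Gamma^d_{cd}\big)+\sqrt{-g}\,p(y),\qquad y=\tfrac12\log(-g^{ab}v_av_b),
\]
under arbitrary variations of $g$ and exact variations of $v$, cf.~\cite{Sc}. This is a $C^2$ function of $(g,\pa g,v)$. Thus~\eqref{E:L1} says that the Hessian $\mathscr L''\big((h,\dot v),(h_1,d\Theta_1)\big)$ has integral zero for all test fields $h_1,\Theta_1$.

Let $\perp$ denote the projection orthogonal to $u$. The second variation of $y$ is $-e^{-2y}g(\bb,\bb_1)-2\dot y\dot y_1$, and $\bb(u)=-e^y(\dot y+\frac12h(u,u))$. Hence the Hessian of $\sqrt{-g}\,p$ is $\sqrt{-g}$ times
\begin{equation}\label{E:HESS}
\rho'\dot y\dot y_1-\nu\,g(\bb^\perp,\bb_1^\perp)+\tfrac12(\rho+p)\big(\dot y\tr h_1^\perp+\dot y_1\tr h^\perp\big)+\mathsf r(h,h_1),
\end{equation}
where $\mathsf r$ is a real symmetric algebraic form with bounded coefficients.

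As in Ipser and Lindblom~\cite{IpLi}, we reduce the fluid perturbation to one scalar. Since $\Lie_K$ acts as $-i\sigma\ne0$, there is a unique decomposition
\[
\dot v=z^{-1}d\theta+\eta,\qquad\eta(K)=0,
\]
with $\theta$ of frequency $\omega$ and azimuthal number $m$. Then $\iota_Kd\dot v=-i\sigma\eta$. So~\eqref{E:L2} is equivalent to $\eta=\sigma^{-1}\mathsf J\bb^\perp$, where $\mathsf J\bb=-iV^2V_*^{-1}\iota_{\bb}dv$ is a bounded Hermitian endomorphism of $u^\perp$. For large $m$ this determines $\eta$ from $(h,\theta)$, and we find
\begin{equation}\label{E:ANSATZ}
\dot y=\tfrac12h(u,u)+\frac{i\sqrt m}{V_*}\theta,\qquad
\bb^\perp=(1-\sigma^{-1}\mathsf J)^{-1}\big(z^{-1}\hat d\theta-i\sqrt m\,\theta\,dt^\perp-h(v,\cdot)^\perp\big).
\end{equation}
Here $\hat d\theta=\pa_i\theta\,(dx^i-\Omega\Phi^idt)$, which annihilates $K$ and has length $|\nabla\theta|_{\hat g}$.

With this $\dot v$, define a sesquilinear form on $H_m\times F_m$ by
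\[
\mathcal Q_z\big((h,\theta),(h_1,\theta_1)\big)=\int_{\R^3}\mathscr L''\Big((h,\dot v),\overline{(h_1,\bar z^{-1}d\theta_1)}\Big)\,dx,
\]
where $(h_1,\theta_1)$ has frequency $\bar\omega$. The quantities $\dot y_1$ and $\bb_1^\perp$ are given by~\eqref{E:ANSATZ} at $\bar z$, without the factor $(1-\sigma^{-1}\mathsf J)^{-1}$. Since $\mathsf J$ is Hermitian, $\mathcal Q_{\bar z}$ is the adjoint of $\mathcal Q_z$. The form is holomorphic in $z$, and its null vectors are modes.

To fix the gauge, write $\cG_\omega X=\Lie_Xg=\pa_aX_b+\pa_bX_a-2\Gamma^c_{ab}X_c$ with $\pa_0=-i\omega$. Let $\cG^0X=\pa_aX_b+\pa_bX_a$ with $\pa_0=-im\Omega$, and let $\cC$ be the adjoint of $\cG^0$ for the \emph{Euclidean} pairing. The symbol of $\cC\cG^0$ is at least $c(m^2+|\xi|^2)$, and $\cG_\omega-\cG^0$ is multiplication by a matrix of $C^1$ norm $O(\sqrt m)$. Therefore
\begin{equation}\label{E:GHOST}
\cC\cG_\omega:H^{s+1}\to H^{s-1}\ \text{ is an isomorphism for }s=-1,0,1,
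\end{equation}
with bounds uniform in $m$ for the norms $\|\cdot\|_s$. We define operators $E,B,A$ by
\[
\mathcal Q_z+\langle\cC h,\cC h_1\rangle=\langle E(z)h+B(z)\theta,h_1\rangle+(B(\bar z)^*h+A(z)\theta,\theta_1).
\]
They are holomorphic in $z$, with $E(z)^*=E(\bar z)$ and $A(z)^*=A(\bar z)$. By~\eqref{E:HESS}--\eqref{E:ANSATZ},
\begin{align}
(A(z)\theta,\theta_1)&=\big((\T-z^{-2})\theta,\theta_1\big)+O(m^{-1/2})\int_Dy^\alpha|\nabla\theta||\nabla\theta_1|\,dx,\label{E:A}\\
B(z)\theta&=\frac{i\sqrt m}{2V_*}\sqrt{-g}\,\rho'\theta\,u\otimes u+O(y^\alpha|\nabla\theta|)\ \text{ in }D,\qquad B(z)\theta=0\ \text{ outside},\label{E:B}\\
\langle E(z)h,h\rangle&=q_\omega(h)+\|\cC h\|_0^2+\langle M(z)h,h\rangle.\label{E:E}
\end{align}
Here $q_\omega(h)$ comes from the gravitational part of $\mathscr L$ and is a real quadratic polynomial in $\omega$, while $M(z)=M(\bar z)^*$ is a bounded multiplication operator. By~\eqref{E:HARDY}, $\|B(z)\theta\|_0\le C\|\theta\|$. The bounds on $M$, on $B$ and on the remainder in~\eqref{E:A} hold on a disc larger than $\mathcal O$, so they also hold for the $z$-derivatives. Since $\Re z<0$, it follows that
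\begin{equation}\label{E:ASIGN}
-C\|\theta\|^2\le\frac{\Im(A(z)\theta,\theta)}{\Im z}\le-c\|\theta\|^2\ \ (z\notin\R),\qquad -C\le A'(z)\le-c\ \ (z\in\R).
\end{equation}

\begin{lemma}\label{L:GAUGE}
Let $(h,\theta)\in H_m\times F_m$ solve
\begin{equation}\label{E:SYS}
E(z)h+B(z)\theta=0,\qquad B(\bar z)^*h+A(z)\theta=0.
\end{equation}
Then $\cC h=0$ and $(h,\dot v)$ is a mode.
\end{lemma}

\begin{proof}
Let $X\in C_c^\infty(\R^3)$ have frequency $\bar\omega$ and azimuthal number $m$. By diffeomorphism invariance, $(\Lie_Xg,\Lie_Xv)$ solves~\eqref{E:L1}--\eqref{E:L2}. Since $\Lie_Xv=d(v(X))+\iota_Xdv$, the pair $(\cG_{\bar\omega}X,\bar z\,v(X))$ is a null vector of $\mathcal Q_{\bar z}$. By density the same is true for $X\in H^2$. Testing~\eqref{E:SYS} with this pair gives $\langle\cC h,\cC\cG_{\bar\omega}X\rangle=0$. The isomorphism~\eqref{E:GHOST} commutes with rotations, so $\cC h=0$. Hence $(h,\theta)$ is a null vector of $\mathcal Q_z$.
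\end{proof}

Since $E(z)$ is in divergence form, for every bounded Lipschitz function $f$ we have
\begin{equation}\label{E:COMM}
\|[E(z),f]h\|_{-1}\le Cm^{-1}\|\nabla f\|_{L^\infty}\|h\|_{1,\operatorname{supp}\nabla f}.
\end{equation}
The next lemma shows that the gravitational field has the sign opposite to~\eqref{E:ASIGN}, and that it does not propagate near the star.

\begin{lemma}[The gravitational operator]\label{L:GRAV}
Let $z\in\mathcal O$ and $h\in H_m$.
\begin{enumerate}
\item[(i)] If $\Im z\ne0$, then $E(z):H_m\to H_m^*$ is invertible and
\[
c\|h\|_1^2-C\|E(z)h\|_{-1}^2\le\sqrt m\,\frac{\Im\langle E(z)h,h\rangle}{\Im z}\le C\|h\|_1^2.
\]
\item[(ii)] If $h$ is supported in $\overline\U$, then $\|h\|_1\le C\|E(z)h\|_{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: symbols.} Freeze the coefficients at a point. Regard $(m,\xi)\in[0,\infty)\times\R^3$ as a nonzero variable, and put $\zeta=(-m\Omega,\xi)$ and $\lambda^2=m^2+|\xi|^2$. The principal symbol $\mathsf q$ of $q_\omega$ is $-\sqrt{-g}/16\pi$ times that of $\dot G^{ab}$. The symbol of the linearized Ricci tensor is
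\begin{equation}\label{E:RIC}
\tfrac12\big(\zeta^c\zeta_c\,h_{ab}+\zeta_a\zeta_b\tr h-\zeta_a\zeta^ch_{cb}-\zeta_b\zeta^ch_{ca}\big).
\end{equation}
If $\zeta$ is not null, the kernel of $\mathsf q$ consists of the gauge tensors $\zeta\odot X=\zeta\otimes X+X\otimes\zeta$. If $\zeta$ is null, it consists of the tensors $h^{TT}+\zeta\odot X$, where $h^{TT}$ is tangent to the slice, traceless and transverse to $\xi$.

Let $\mathsf e$ be the sum of $\mathsf q$ and the symbol of $\cC^*\cC$. The two summands have orthogonal ranges. So $\ker\mathsf e$ consists of the elements of $\ker\mathsf q$ which are Euclidean orthogonal to all gauge tensors. If $0\ne h\in\ker\mathsf e$, it follows that $\zeta$ is null and $h^{TT}\ne0$.

Now vary $\omega=-\zeta_0$. Differentiating $\mathsf q(\zeta\odot X)=0$ shows that gauge tensors are null vectors of the restriction of the form $\pa_\omega\mathsf q$ to $\ker\mathsf q$. On $h^{TT}$ the form $\mathsf q$ equals
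\[
\frac{\sqrt{-g}}{32\pi}\big(N^{-2}(\omega-w\Phi\cdot\xi)^2-|\xi|_{\bar g}^2\big)|h^{TT}|_{\bar g}^2.
\]
Hence, for $h\in\ker\mathsf e$,
\begin{equation}\label{E:KREIN}
m\,\pa_\omega\mathsf q(h,h)=\frac{\sqrt{-g}}{16\pi N^2}\,m\,(m\Omega-w\Phi\cdot\xi)\,|h^{TT}|_{\bar g}^2.
\end{equation}
Suppose that $h\ne0$ and $w\Phi\cdot\xi=mw$. Then $m\Omega-w\Phi\cdot\xi=m(\Omega-w)\ge0$ by Lemma~\ref{L:DRAG}. This number is nonzero because $\zeta$ is a nonzero null covector. Thus~\eqref{E:KREIN} is strictly positive.

The values of $(g,w,w\Phi)$ form a precompact set, and the argument applies on its closure. By compactness and homogeneity, for all $h$ and $(m,\xi)$,
\begin{equation}\label{E:SYM1}
c\lambda^2|h|^2\le m\,\pa_\omega\mathsf q(h,h)+C\lambda^{-2}|\mathsf eh|^2+C|w\Phi\cdot\xi-mw|^2|h|^2.
\end{equation}
Over $\overline\U$ the condition $\Phi\cdot\xi=m$ means that $\zeta(K)=0$. Then $\zeta$ is spacelike and $\mathsf e$ is injective. So over $\overline\U$
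\begin{equation}\label{E:SYM2}
c\lambda^2|h|^2\le\lambda^{-2}|\mathsf eh|^2+|\Phi\cdot\xi-m|^2|h|^2.
\end{equation}

\emph{Step 2: localization.} Take a partition of unity $\sum_j\chi_j^2=1$ by translates of one function at a small scale $\ell$. By Plancherel's theorem we may apply~\eqref{E:SYM1} to each $\chi_jh$, with coefficients frozen on the support of $\chi_j$. Now sum over $j$.

Unfreezing the coefficients costs $C\ell\|h\|_1^2$. The lower order terms, the commutators with the $\chi_j$, and the replacement of $m\Omega$ by $\omega$ or $\Re\omega$ cost $C_\ell m^{-1/2}\|h\|_1^2$. By duality, $\sum_j\|\chi_jf\|_{-1}^2\le C\|f\|_{-1}^2$ when $m\ell\ge1$. Finally $\Phi(h_{ab})-imh_{ab}=O(|h|)$ for $h\in H_m$, so the last term of~\eqref{E:SYM1} contributes only errors of the same size. Taking $\ell$ small and then $m$ large, we obtain
\[
c\|h\|_1^2\le m\,\pa_\omega q_\omega(h)\big|_{\Re\omega}+C\|E(z)h\|_{-1}^2.
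\]
The same argument applied to~\eqref{E:SYM2} proves (ii).

Since $q_\omega(h)$ is a real quadratic polynomial, $\Im q_\omega(h)=\sqrt m\,\Im z\;\pa_\omega q_\omega(h)|_{\Re\omega}$. Also $|\pa_\omega q_\omega(h)|\le C\|h\|_0\|h\|_1$ and $|\Im\langle M(z)h,h\rangle|\le C|\Im z|\|h\|_0^2$. This proves the inequalities in (i). They show that $E(z)$ and its adjoint $E(\bar z)$ are bounded below, so $E(z)$ is invertible.
\end{proof}

We turn to the fluid. In the next lemma and its preparation, lengths and gradients refer to $\hat g$, and $\nabla'$ is the part of the gradient orthogonal to $\Phi$. Let $W_0$ be $-s_*^2V_*^{-2}\nabla y/|\nabla y|^2$, multiplied by a rotation invariant cutoff which equals $1$ near $\pa D$. Put $W=W_0/\max(1,|W_0||\Phi|)$. Then $W$ is Lipschitz, orthogonal to $\Phi$, and $|W||\Phi|\le1$. By~\eqref{E:SSTAR}, $W=W_0$ on $\pa D$. Define
\begin{equation}\label{E:DEFECT}
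\mathcal D(\theta)=\int_D\nu\Big(|\nabla'\theta-mW\theta|^2+m^2\big(|\Phi|^{-2}-|W|^2\big)|\theta|^2\Big)\,d\mu.
\end{equation}
Both terms of the integrand are nonnegative.

\begin{lemma}[Surface waves]\label{L:FLUID}
\begin{enumerate}
\item[(i)] $\T$ is compact. For each $a>0$ at most $C_am$ of its eigenvalues exceed $a$.
\item[(ii)] Uniformly in $\theta\in F_m$, as $m\to\infty$,
\begin{equation}\label{E:DID}
\mathcal D(\theta)=\|\theta\|^2-s_*^2(\T\theta,\theta)+o(1)\|\theta\|^2.
\end{equation}
Moreover $\|\T\|\to s_*^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Compactness follows from~\eqref{E:LAYER} and Rellich's theorem. Choose $\beta$ so that $D\setminus S_\beta$ contributes at most $\frac a2\|\theta\|^2$ to $(\T\theta,\theta)$. For $\ell\ll\beta$, take a maximal $\ell/m$-separated set $\{x_j\}$ in a meridional section of $S_\beta$, using Euclidean distance. This section lies within distance $C/(\beta m)$ of a curve of finite length, so there are at most $C_{\beta,\ell}m$ points $x_j$.

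On the orbit of each $x_j$ take a maximal $\ell/m$-separated set. The balls of radius $2\ell/m$ about all these points cover $S_\beta$, lie in $S_{\beta/2}$, and have overlap bounded by an absolute constant. If $\theta\in F_m$ has mean zero on the balls about the $x_j$, then by rotation it has mean zero on all the balls. Poincar\'e's inequality then gives
\[
m\int_{S_\beta}y^{\alpha-1}|\theta|^2\,dx\le C_\beta\ell^2\|\theta\|^2.
\]
For small $\ell$ we conclude that $\T\le a$ on a subspace of codimension at most $C_am$.

(ii) We have $|\nabla\theta|^2=|\nabla'\theta|^2+m^2|\Phi|^{-2}|\theta|^2$. Expanding~\eqref{E:DEFECT} and integrating by parts gives
\[
\mathcal D(\theta)=\|\theta\|^2+m\int_D\dv_\mu(\nu W)\,|\theta|^2\,d\mu.
\]
By~\eqref{E:EOS}, the function $y^{1-\alpha}\big(\dv_\mu(\nu W)+s_*^2V_*^{-2}\rho'\big)$ is bounded and tends to zero at $\pa D$. Together with~\eqref{E:HARDY}--\eqref{E:LAYER} this proves~\eqref{E:DID}. In particular $\limsup\|\T\|\le s_*^{-2}$.

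The minimum in~\eqref{E:SSTAR} is attained on a circle off the axis. On this circle $|W||\Phi|=1$ and $W=-b\nabla y$ with a constant $b>0$. Let $\theta=fe^{im\phi-mby}$, where $f$ is a rotation invariant cutoff to a small neighbourhood of the circle. Circularity gives $\nabla'\phi=0$. The terms of $\mathcal D(\theta)$ without $\nabla f$ are therefore at most $\epsilon\|\theta\|^2$, where $\epsilon$ tends to zero with the size of the neighbourhood. Also $\int\nu|\nabla f|^2e^{-2mby}\,d\mu\le C_fm^{-1-\alpha}$, while $\|\theta\|^2\ge c_fm^{1-\alpha}$. Hence $\liminf\|\T\|\ge s_*^{-2}$.
\end{proof}

The remaining two lemmas concern the vacuum region. The first is a version of Kato's theorem~\cite{Ka} for systems, proved by his method.

\begin{lemma}\label{L:KATO}
Let $\mathsf g$ be a smooth Riemannian metric and $\lambda$ a smooth real function near infinity in $\R^3$. Assume that $\mathsf g_{ij}\to\delta_{ij}$, $\lambda\to\lambda_0>0$ and $|\pa\mathsf g|+|\pa\lambda|=o(1/r)$. If a smooth vector valued $Z\in H^1$ satisfies
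\[
|\Delta_{\mathsf g}Z+\lambda Z|\le o(1/r)\big(|Z|+|\nabla Z|\big),
\]
then $Z=0$ near infinity.
\end{lemma}

\begin{proof}
Replacing $(\mathsf g,\lambda)$ by $(|dr|_{\mathsf g}^2\mathsf g,|dr|_{\mathsf g}^{-2}\lambda)$ preserves the hypotheses. So we may assume that $\mathsf g=dr^2+\mathsf g_r$, with $\pa_r\mathsf g_r=(2+o(1))\mathsf g_r/r$. In this proof $\int$ is the integral over a sphere against $r^{-2}d\mathrm{vol}_{\mathsf g_r}$, primes are $r$-derivatives, and $\nabla_S$ is the tangential gradient.

For $l\ge0$ let $\varphi=lr^{1/3}$ and $f=re^\varphi Z$. Uniformly in $l$,
\[
f''-2\varphi'f'+(\lambda+\varphi'^2-\varphi'')f+\Delta_{\mathsf g_r}f=o(1/r)\big(|f'|+|\nabla_Sf|+(1+\varphi')|f|\big).
\]
For $l\ge1$ put
\[
I_l=\int|f'|^2+(\lambda+\varphi'^2-r^{-7/6})|f|^2-|\nabla_Sf|^2,
\]
and define $I_0$ in the same way with $l=0$, omitting $r^{-7/6}$. Since $r\varphi''=-\frac23\varphi'$,
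\[
rI_l'=\int\Big(4r\varphi'|f'|^2-\tfrac43\varphi'\Re(f\cdot\bar f')-\tfrac43\varphi'^2|f|^2+2|\nabla_Sf|^2\Big)+o(1)\int\big(|\nabla f|^2+(1+\varphi'^2)|f|^2\big).
\]
Use $\frac43\varphi'|f||f'|\le\frac1{12}\varphi'^2|f|^2+\frac{16}3|f'|^2$. We find an $r_0$, independent of $l$, beyond which $rI_0$ and all $r^{3/2}I_l$ with $l\ge1$ are nondecreasing. Since $I_0$ is integrable, $I_0\le0$ for $r\ge r_0$.

Suppose that $Z$ does not vanish identically on some sphere $r=r_1\ge r_0$. Then $I_l(r_1)>0$ for some large $l$, and so $I_l>0$ for all $r\ge r_1$. With $J=\int|rZ|^2$,
\[
e^{-2\varphi}I_l=I_0+\varphi'J'+\big(2\varphi'^2+o(\varphi'/r)-r^{-7/6}\big)J.
\]
Since $J$ is integrable, $J'\le0$ at arbitrarily large radii. There the right side is nonpositive, which is a contradiction.
\end{proof}

For the next lemma we couple a wave equation for the curvature to transport equations for the frame, in the spirit of~\cite{AlIoKl}. We transport along $\pa_t$, so that at fixed frequency the transport equations are algebraic.

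\begin{lemma}[Unique continuation modulo gauge]\label{L:VAC}
Let $z\in\mathcal O$ and $h\in H_m$.
\begin{enumerate}
\item[(i)] If $z$ is real and $\dot G=0$ over $D^e$, then $h$ is pure gauge outside the star.
\item[(ii)] If $h$ is pure gauge outside the star, then $h=\Lie_Xg$ there for an $X$ with frequency $\omega$, azimuthal number $m$, and
\begin{equation}\label{E:XBOUND}
|X|\le Cm^{-2}\big(|\nabla h|+m|h|\big)\quad\text{almost everywhere in }D^e.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Use the orthonormal coframe $e^0=Ndt$, $e^i=(\bar g^{1/2})_{ij}(dx^j-w\Phi^jdt)$. Its connection matrix $\Gamma$ and curvature components $R$ satisfy
\begin{equation}\label{E:CARTAN}
de+\Gamma\wedge e=0,\qquad d\Gamma+\Gamma\wedge\Gamma=\tfrac12R\,e\wedge e.
\end{equation}
They are bounded, with $\pa^j\Gamma=O(r^{-1-\tau-j})$ and $\pa^jR=O(r^{-2-\tau-j})$ at infinity. The tensor $h$ induces $\dot e^A=\frac12h^A{}_Be^B$, and then $\dot\Gamma$ and $\dot R$, with $|\dot\Gamma|\le C(|\nabla h|+m|h|)$. An infinitesimal diffeomorphism $X$, combined with an infinitesimal Lorentz rotation, changes $h$ by $\Lie_Xg$ and changes $(\dot e,\dot\Gamma)$ by
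\[
\delta e=dX+\Gamma X-\Lambda e,\qquad\delta\Gamma=d\Lambda+[\Gamma,\Lambda]+R(X,e),
\]
where $\Lambda$ is an arbitrary field with values in the complexified Lorentz algebra. If $(X,\Lambda)$ has frequency $\omega$, then
\begin{equation}\label{E:ALG}
(\delta e,\delta\Gamma)(\pa_t)=\big(-i\omega+\mathsf M(x)\big)(X,\Lambda)
\end{equation}
with a bounded matrix $\mathsf M$. For large $m$ this map is pointwise invertible.

(i) Here $m$ is fixed and constants may depend on it. By~\eqref{E:ALG} there is a unique such transformation over $D^e$ after which $\dot e(\pa_t)=0$ and $\dot\Gamma(\pa_t)=0$. Its generator $(X,\Lambda)$ lies in $L^2$. Let $Z$ be the array $\dot R$ in the new gauge; it lies in $H^{-1}$ near infinity. Linearizing~\eqref{E:CARTAN} and contracting with $\pa_t$ gives
\[
\big(-i\omega+\mathsf M_1(x)\big)(\dot e,\dot\Gamma)=\big(0,Z(e(\pa_t),e)\big)
\]
with another bounded matrix $\mathsf M_1$. Thus $(\dot e,\dot\Gamma)=\mathsf S(x)Z$, where $\mathsf S$ is smooth, and bounded with all derivatives near infinity.

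The Bianchi identities give $\Box R=R*R+\nabla\nabla\mathrm{Ric}$ for every metric. Over $D^e$ both the Ricci tensor and its linearization vanish. We linearize the identity in frame components. Apart from the scalar wave operator applied to $Z$, each term contains one of $Z,\dot e,\dot\Gamma$, or a first derivative of one of them, with a smooth coefficient of size $O(r^{-1-\tau})$. The scalar wave operator is
\[
-N^{-2}(\pa_t+w\Phi)^2+N^{-1}\dv_{\bar g}(N\nabla\,\cdot\,),
\]
and $\Phi$ acts on $Z$ as $im$ plus a constant matrix. Substituting $(\dot e,\dot\Gamma)=\mathsf SZ$, we obtain a closed system on $D^e$,
\[
\Delta_{\bar g}Z+\omega^2N^{-2}Z=\mathsf a\cdot\nabla Z+\mathsf a_0Z,
\]
where $\mathsf a,\mathsf a_0$ are smooth and, with all their derivatives, $O(r^{-1-\tau})$. By elliptic regularity $Z$ is smooth and lies in $H^1$ near infinity. Since $\omega$ is real and nonzero, Lemma~\ref{L:KATO} gives $Z=0$ near infinity. Aronszajn's unique continuation theorem~\cite{Ar} holds for elliptic systems with scalar principal part, and $D^e$ is connected. So $Z=0$, and hence $\dot e=0$, on $D^e$.

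(ii) Suppose first that $X$ has frequency $\omega$. The forms $\dot e$ and $dX+\Gamma X$ have the same symmetric part, so $(\dot e,\dot\Gamma)=(\delta e,\delta\Gamma)$ for some $\Lambda$. By~\eqref{E:ALG}, $|\Lambda|\le Cm^{-1}(|\nabla h|+m|h|)$. The first row of~\eqref{E:ALG} gives $|X|\le Cm^{-1}(|h|+|\Lambda|)$, and~\eqref{E:XBOUND} follows.

In particular no nonzero Killing field of $\R\times D^e$ has frequency $\omega$. So $\Lie_{\pa_t}+i\omega$ is bijective on the finite dimensional space of Killing fields. For a general $X$ the field $(\Lie_{\pa_t}+i\omega)X$ is Killing. Thus $X$ has frequency $\omega$ after we subtract a Killing field. Then $\Lie_\Phi X-imX$ is a Killing field of frequency $\omega$, so it vanishes.
\end{proof}

\section{Proof of the main theorem}\label{S:PROOF}

We first construct a mode in the closed upper half plane, and then show that it is visible from outside the star.

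\begin{proposition}\label{P:MODE}
For every small $\delta>0$ and all $m\ge m(\delta)$, system~\eqref{E:SYS} has a solution with $\theta\ne0$, $\Im z\ge0$ and $|z+s_*|\le2\delta$.
\end{proposition}

\begin{proof}
We use the following form of Rouch\'e's theorem. Let $\mathcal F_s(z)$ be bounded operators, norm continuous for $s\in[0,1]$ and $z$ in a closed rectangle, holomorphic in $z$, and invertible on the boundary of the rectangle. Then either every $\mathcal F_s$ is invertible on the whole rectangle, or none is. Indeed the set of such $s$ is open. It is also closed, because the maximum principle bounds the inverses uniformly.

\emph{Step 1: a contour for the fluid.} For real $x$ let $\lambda_1(x)\ge\lambda_2(x)\ge\dots$ be the min-max values of $A(x)$. By~\eqref{E:ASIGN} they decrease in $x$ at a rate of at least $c$. By~\eqref{E:A} and Lemma~\ref{L:FLUID}(i), $\lambda_j\le-c$ for $j>Cm$. So, for a small constant $c_1$, the set of $x$ at which some $|\lambda_j(x)|$ is less than $c_1\delta/m$ has measure less than $\delta/2$. Choose $x_-\in[-s_*-\delta,-s_*-\delta/2]$ outside this set, and let $x_+=-s_*+\delta$. By Lemma~\ref{L:FLUID}(ii), $\lambda_1(x_-)>0$ and $\lambda_1(x_+)\le-c\delta$. Hence $A(x_0)$ is not invertible for some $x_0\in(x_-,x_+)$.

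Let $\mathcal R=[x_-,x_+]+i[-\delta,\delta]$. We use the gap at $x_\pm$ when $|\Im z|\ll\delta/m$, and~\eqref{E:ASIGN} otherwise, to get
\begin{equation}\label{E:CONTOUR}
\|A(z)\theta\|\ge c\,\delta\,m^{-1}\|\theta\|,\qquad z\in\pa\mathcal R.
\end{equation}

\emph{Step 2: an a priori bound.} For $\Im z>0$, $0\le s\le1$ and $0\le\eps\le m^{-2}$, define
\[
\mathcal F_{s,\eps}(z)=A(z)+i\eps-s\,B(\bar z)^*E(z)^{-1}B(z).
\]
The operator $B(\bar z)^*:H_m\to F_m$ factors through $L^2(D)$, so it is compact. By~\eqref{E:A}, $\mathcal F_{s,\eps}(z)$ is therefore Fredholm of index zero.

Suppose that $\mathcal F_{s,\eps}(z)\theta=0$ with $\|\theta\|=1$, and put $h=-E(z)^{-1}B(z)\theta$. Since $\Im\langle h,B(z)\theta\rangle=\Im\langle E(z)h,h\rangle$,
\[
0=\Im(A(z)\theta,\theta)+\eps+s\Im\langle E(z)h,h\rangle+s\Im\langle h,(B(\bar z)-B(z))\theta\rangle.
\]
The last term is $O(s\,m^{-1}\|h\|_1\Im z)$, and $\|E(z)h\|_{-1}\le C/m$. By~\eqref{E:ASIGN} and Lemma~\ref{L:GRAV}(i),
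\begin{equation}\label{E:APRIORI}
\frac{\eps}{\Im z}+s\,m^{-1/2}\|h\|_1^2\le C_0.
\end{equation}
This bound on $h$ is uniform up to the real axis. Lemma~\ref{L:GRAV}(ii) and~\eqref{E:COMM} improve it near the star:
\begin{equation}\label{E:NEAR}
s\|\chi h\|_1\le Cs\big(\|B(z)\theta\|_{-1}+m^{-1}\|h\|_1\big)\le Cm^{-3/4}.
\end{equation}
Consequently
\begin{equation}\label{E:ASMALL}
\|A(z)\theta\|\le\eps+Cs\,m^{-1}\|\chi h\|_1\le Cm^{-7/4}.
\end{equation}
By~\eqref{E:CONTOUR}, $z\notin\pa\mathcal R$ when $m$ is large.

\emph{Step 3: homotopy.} Fix $0<\eps\le m^{-2}$. Apply Rouch\'e's theorem to $A+is\eps$ on $\mathcal R$. It shows that $A+i\eps$ fails to be invertible at some point of $\mathcal R$. By~\eqref{E:ASIGN} and~\eqref{E:APRIORI} that point has $\Im z\ge\eps/C_0$.

By Step 2, every $\mathcal F_{s,\eps}$ is invertible on the boundary of $\mathcal R\cap\{\Im z\ge\eps/(2C_0)\}$. A second application of Rouch\'e's theorem gives a point $z_\eps$ of this rectangle and a unit vector $\theta_\eps$ with $\mathcal F_{1,\eps}(z_\eps)\theta_\eps=0$.

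Now let $\eps\to0$ with $m$ fixed. By~\eqref{E:APRIORI} the corresponding $h_\eps$ are bounded in $H_m$. Along a subsequence $z_\eps\to z$, and $(h_\eps,\theta_\eps)$ converges weakly to a solution $(h,\theta)$ of~\eqref{E:SYS}. By~\eqref{E:A} and~\eqref{E:ASMALL} we have $(\T\theta_\eps,\theta_\eps)\ge c$. Since $\T$ is compact, $\theta\ne0$.
\end{proof}

\begin{proposition}[The tidal field]\label{P:TIDE}
Let $(h_m,\theta_m)$ solve~\eqref{E:SYS} at $z=z_m$, with $\|\theta_m\|=1$ and $z_m\to-s_*$ as $m\to\infty$. Then $h_m$ is pure gauge outside the star for at most finitely many $m$.
\end{proposition}

\begin{proof}
Suppose otherwise and pass to a subsequence. We usually drop the index $m$. Let $X$ be given by Lemma~\ref{L:VAC}(ii).

\emph{Step 1: the metric is controlled by its source.} By Lemma~\ref{L:GAUGE}, $\cC\cG_\omega X=0$ on $D^e$. Take smooth cutoffs $\chi_1,\chi_2$ which vanish near $\overline D$, with $\chi_1=1$ near $\operatorname{supp}(1-\chi)$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Commuting them with $\cC\cG_\omega$ and using~\eqref{E:GHOST} and~\eqref{E:XBOUND}, we get
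\[
\|(1-\chi)h\|_1\le C\|\chi_1X\|_2\le C\|\chi_2X\|_1\le C\|X\|_{L^2(D^e)}\le Cm^{-2}\|h\|_1.
\]
Lemma~\ref{L:GRAV}(ii) gives $\|\chi h\|_1\le C\|B(z)\theta\|_{-1}+Cm^{-1}\|h\|_1$. Therefore
\begin{equation}\label{E:HSOURCE}
\|h\|_1\le Cm^{-1}\|B(z)\theta\|_0.
\end{equation}
Since $K$ is Killing, $h(K,K)=-2i\sigma\,g(X,K)+X\big(g(K,K)\big)$ over $D^e$. By~\eqref{E:XBOUND},
\begin{equation}\label{E:HKK}
|h(K,K)|\le Cm^{-1/2}\big(m^{-1}|\nabla h|+|h|\big)\quad\text{in }\U\cap D^e.
\end{equation}

\emph{Step 2: the fluid concentrates at the surface.} Let $\Psi=(L+my)^{\alpha-1}$ with a large constant $L$, and put
\[
I=\int_D\Psi y^\alpha|\nabla\theta|^2\,dx,\qquad J=m\int_D\Psi y^{\alpha-1}|\theta|^2\,dx.
\]
Splitting $D$ at $my=L$ gives $J\le C_L+CL^{-1}I$. Also $|\theta\nabla\Psi|\le CL^{-1}\Psi|\nabla\theta|$. By~\eqref{E:B}, for $m\ge L$,
\[
\|B(z)\theta\|_0^2\le Cm^{1-\alpha}(I+J),\qquad\|B(\bar z)(\Psi\theta)\|_0^2\le Cm^{\alpha-1}(I+J).
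\]
Test the second equation of~\eqref{E:SYS} with $\Psi\theta$. By~\eqref{E:A} and~\eqref{E:HSOURCE},
\[
I\le CJ+C(L^{-1}+m^{-1/2})I+Cm^{-2}(I+J).
\]
For large $L$ and then large $m$ we obtain $I+J\le C$. Hence
\begin{equation}\label{E:HSIZE}
\|h\|_1^2\le Cm^{-1-\alpha}.
\end{equation}
In particular $\|A(z)\theta\|\to0$. So $(\T\theta,\theta)\to s_*^{-2}$, and $\epsilon_m:=\mathcal D(\theta)+1/m\to0$ by~\eqref{E:DID}.

\emph{Step 3: rescaling.} By~\eqref{E:LAYER} there is a fixed $\beta$ for which $f=m^{2-\alpha}|\theta|^2\mathbf 1_{S_\beta}$ has integral at least $c$. Let $\mathsf d$ be the integrand of~\eqref{E:DEFECT}. By~\eqref{E:HARDY} and~\eqref{E:HSIZE}, the function
\[
F=\big(y^\alpha|\nabla\theta|^2+y^{\alpha-2}|\theta|^2+\epsilon_m^{-1}\mathsf d\big)\mathbf 1_D+m^{1+\alpha}\big(|\nabla h|^2+m^2|h|^2\big)
\]
has integral at most $C$. We claim that there are points $x_m\in\pa D$ with
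\begin{equation}\label{E:POINT}
\int\frac{F\,dx}{(1+m|x-x_m|)^4}\le Ca_m^2,\qquad a_m^2:=\int_{|x-x_m|\le C/m}f\,dx>0.
\end{equation}
To see this, integrate both sides over all centres in $\R^3$, using balls of radius $1/m$. By Fubini's theorem some centre satisfies~\eqref{E:POINT}. Its ball meets $S_\beta$, so we may move it to $\pa D$ at the cost of enlarging $C$.

Put $x=x_m+\tilde x/m$ and
\[
\tilde\theta_m=a_m^{-1}m^{-(1+\alpha)/2}\theta,\qquad\tilde h_m=a_m^{-1}m^{\alpha/2}h.
\]
We may assume that $x_m\to x_\infty$. Use linear coordinates $\tilde x_1,\tilde x_2,\tilde x_3$ which are orthonormal for $\hat g(x_\infty)$, with $\tilde x_3$ along the outer normal. Then $my$ converges locally uniformly to a positive multiple of $-\tilde x_3$. By~\eqref{E:POINT}, along a subsequence, $\tilde\theta_m\rightharpoonup\tilde\theta$ in $H^1_{\rm loc}(\{\tilde x_3<0\})$ and $\tilde h_m\rightharpoonup\tilde h$ in $H^1_{\rm loc}(\R^3)$. Moreover
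\begin{equation}\label{E:TEMP}
(1+|\tilde x|)^{-2}\tilde h\in L^2(\R^3).
\end{equation}
The normalization and Rellich's theorem give $\tilde\theta\ne0$.

The operator $\Phi(x_\infty)\cdot\nabla$ acts as $i$ on $\tilde\theta$ and on $\tilde h$. So $\Phi(x_\infty)\ne0$. We take $\tilde x_1$ along it and put $k=1/|\Phi(x_\infty)|_{\hat g}$. Since $\epsilon_m\to0$, both terms of~\eqref{E:DEFECT} vanish in the limit. Thus $\nabla'\tilde\theta=W(x_\infty)\tilde\theta$ and $|W(x_\infty)|_{\hat g}=k$. As $W$ points along the outer normal,
\[
\tilde\theta=c_1e^{ik\tilde x_1+k\tilde x_3},\qquad c_1\ne0.
\]

\emph{Step 4: the limiting field equation.} We pass to the limit in $E(z)h+B(z)\theta=0$, recalling that $\cC h=0$. Divide the equation by $a_mm^{2-\alpha/2}$. The lower order terms of $E$ and the remainder in~\eqref{E:B} then tend to zero in distributions. The main term of~\eqref{E:B} is comparable to $(my)_+^{\alpha-1}\tilde\theta_m$. This is bounded in $L^2_{\rm loc}(\R^3)$ by~\eqref{E:POINT}, so nothing concentrates on $\{\tilde x_3=0\}$. Hence $e^{-i\Omega t}\tilde h$ solves the Einstein equations linearized at the constant metric $g(x_\infty)$,
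\[
\dot G=c_2\,(-\tilde x_3)_+^{\alpha-1}e^{-i\Omega t}\,\tilde\theta\;u\otimes u,\qquad c_2\ne0.
\]
This solution is constant along $u(x_\infty)$. By~\eqref{E:RIC}, the $uu$-component of its linearized Ricci tensor at $t=0$ is therefore $-\frac12\Delta\psi$, where $\psi=\tilde h(u,u)$. Together with~\eqref{E:HKK} we obtain
\[
\Delta\psi=-c_1c_2(-\tilde x_3)_+^{\alpha-1}e^{ik\tilde x_1+k\tilde x_3}\ \text{ in }\R^3,\qquad\psi=0\ \text{ for }\tilde x_3>0.
\]
The derivative $\pa_2\psi$ is harmonic and vanishes on a half space, so it is zero. Thus $\psi=e^{ik\tilde x_1}\psi_0(-\tilde x_3)$. Solving the ordinary differential equation for $\psi_0$ gives, as $s\to\infty$,
\[
\psi_0(s)=-\frac{c_1c_2}k\int_0^s\sinh\big(k(s-s')\big)\,s'^{\,\alpha-1}e^{-ks'}\,ds'\sim-\frac{c_1c_2\,\Gamma(\alpha)}{(2k)^{\alpha+1}}\,e^{ks}.
\]
This exponential growth contradicts~\eqref{E:TEMP}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{T:CFS}.} Apply Proposition~\ref{P:MODE} with $\delta$ tending to zero slowly as $m\to\infty$. For every large $m$ we get a solution of~\eqref{E:SYS} with $\|\theta\|=1$, $\Im z_m\ge0$ and $z_m\to-s_*$. It is a mode by Lemma~\ref{L:GAUGE}. By Proposition~\ref{P:TIDE} it is not pure gauge outside the star once $m$ is large. By Lemma~\ref{L:VAC}(i), $z_m$ is then not real. So $\omega_m=m\Omega+\sqrt m\,z_m$ has positive imaginary part and the stated real part.

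It remains to bound $\Im\omega_m$ from above. Estimates~\eqref{E:APRIORI} and~\eqref{E:NEAR} apply with $s=1$ and $\eps=0$. They give $\|h\|_1\le Cm^{1/4}$ and $\|\chi h\|_1\le Cm^{-3/4}$. Let $O$ be a rotation invariant open set whose $L/m$-neighbourhood $O'$ lies in $\U\cap D^e$. Lemma~\ref{L:GRAV}(ii) and~\eqref{E:COMM}, with a Lipschitz cutoff, give
\[
\|h\|_{1,O}\le CL^{-1}\|h\|_{1,O'}.
\]
Fix $L=2C$ and iterate this about $cm$ times, starting from a neighbourhood of $\operatorname{supp}\nabla\chi$. We get $\|[E,\chi]h\|_{-1}\le e^{-cm}$. By~\eqref{E:SYS},
\[
\langle E(z)\chi h+B(z)\theta,\chi h\rangle+(B(\bar z)^*\chi h+A(z)\theta,\theta)=\langle[E,\chi]h,\chi h\rangle.
\]
By~\eqref{E:ASIGN} and Lemma~\ref{L:GRAV}(i), the imaginary part of the left side is at most
\[
\big(-c+Cm^{-1/2}\|\chi h\|_1^2+Cm^{-1}\|\chi h\|_1\big)\Im z_m\le-\tfrac c2\Im z_m.
\]
Hence $\Im\omega_m\le e^{-cm}$, after decreasing $c$.\hfill$\Box$

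\section{Existence of slowly rotating equilibria}\label{S:EX}

We prove Theorem~\ref{T:EX} by the implicit function theorem. We fix the central value of $y$ rather than the constant $V_*$; this is why no value of $\kappa$ has to be excluded. The analysis of the kernel rests on the equations of Hartle~\cite{Ha} and on maximum principle arguments of the kind used in~\cite{MaReVe}.

In isotropic coordinates $g_\kappa=-e^{2U}dt^2+e^{-2U}\mathsf g$, where $\mathsf g$ is conformally flat. The metric coefficients solve Poisson equations with H\"older continuous sources, so $g_\kappa\in C^2$. The metric is Schwarzschild outside the star, $y=\kappa+U(0)-U$, and $U$ has positive radial derivative for $r>0$.

\medskip\noindent{\bf Proof of Theorem~\ref{T:EX}.} \emph{Step 1: the reduced equations.} Fix $q>3$, $\tau=\frac34$, and an open ball $\U$ about the origin which contains the closed static star. Let $\mathcal X$ and $\mathcal Y$ be the spaces of circular symmetric tensors which are also invariant under $x^3\mapsto-x^3$, with the respective norms
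\[
\sum_{j\le2}\big\|(1+r)^{\tau+j-3/q}\pa^jh\big\|_{L^q},\qquad\big\|(1+r)^{\tau+2-3/q}f\big\|_{L^q}.
\]
Elements of $\mathcal X$ are $C^1$ and satisfy $|h|+r|\pa h|=O(r^{-\tau})$.

Let $g=g_\kappa+h$, with $h\in\mathcal X$ and $\Omega$ small. Define $T$ by $u=K/V$ and $y=\kappa+\log(V(0)/V)$ in $\U$, and by zero outside. Since $K$ is Killing and $e^yV$ is constant, $T$ is divergence free.

Let $g_1$ be a metric with the same symmetries which is $C^2$-close to $g_\kappa$ and equal to it outside $\U$. Let $Y$ be the vector field $\dv_{g_1}g$. Consider the matrix equation
\begin{equation}\label{E:RED}
\mathcal N(h;\Omega,g_1):=\sqrt{-g}\,(G^{ab}-8\pi T^{ab})+(\Lie_Yg)_{ab}=0.
\end{equation}
The map $\mathcal N$ takes values in $\mathcal Y$ and vanishes at $(0;0,g_\kappa)$. Since $\rho,p\in C^1$, both $\mathcal N$ and its derivative in $h$ are continuous.

By the Bianchi identity, the first term of~\eqref{E:RED} is $L^2$-orthogonal to $\Lie_Xg$ for every stationary $X$ with the regularity and decay of $Y$. Taking $X=Y$, we see that both terms of~\eqref{E:RED} vanish separately. So solutions of~\eqref{E:RED} solve the Einstein equations. Linearizing the orthogonality gives the same splitting for the kernel of $L=\pa_h\mathcal N(0;0,g_\kappa)$.

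\emph{Step 2: $L$ is Fredholm of index zero.} At $\zeta=(0,\xi)\ne0$ the two terms of the principal symbol are again orthogonal. An element of its kernel is therefore of the form $\zeta\odot X$ by~\eqref{E:RIC}, and satisfies $\zeta^ah_{ab}=0$. Since $\zeta$ is spacelike, it vanishes. So $L$ is elliptic, and so are the analogous operators along the segment of static metrics from $g_M$ to $g_\kappa$.

We use the following facts from~\cite{LoMc}, valid for $0<\tau<1$. A homogeneous second order elliptic system with constant coefficients on $\R^3$ is an isomorphism between the above weighted spaces. An elliptic system whose continuous leading coefficients tend to such constants is Fredholm. The lower order terms of $L$ decay fast enough to be compact, and all operators commute with the symmetries. By homotopy, $L:\mathcal X\to\mathcal Y$ has index zero.

\emph{Step 3: elements of the kernel are pure gauge.} Let $Lh=0$. By Step 1, $h$ solves the linearized Einstein equations with $\dot y=\dot U(0)-\dot U$, and $\dv_{g_\kappa}h$ is Killing. By symmetry this vector field is spatial. It is thus a decaying conformal Killing field of $\R^3$, so
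\begin{equation}\label{E:DIVFREE}
\dv_{g_\kappa}h=0.
\end{equation}
Linearize~\eqref{E:TWIST} at $w=\Omega=0$ and test with $(\pm\dot w-\eps)_+$. This gives $\dot w=0$, that is, $h_{0i}=0$.

The operator $L$ commutes with $O(3)$. So we may assume that $h$ belongs to a single spherical harmonic degree $\ell$. By the symmetries, $\ell$ is even and $h$ is of polar type, built from the Legendre function $P_\ell$. We claim that for $r>0$
\begin{equation}\label{E:PUREGAUGE}
h=\Lie_Xg_\kappa,\qquad X\text{ spatial},\qquad X(-x)=-X(x),\qquad|X|\le Cr(1+r)^{-\tau}.
\end{equation}

\emph{Case $\ell=0$.} A radial field $X$ of this size removes the perturbation of the area radius $R$. The remaining perturbation solves the linearization of the Tolman-Oppenheimer-Volkoff system
\[
\pa_R\mathsf m=4\pi R^2\rho(y),\qquad\pa_Ry=-\frac{\mathsf m+4\pi R^3p(y)}{R(R-2\mathsf m)},
\]
with $\dot{\mathsf m}=\dot y=0$ at the centre. On bounded intervals this gives $|\pa_R\dot y|\le CR\sup_{[0,R]}|\dot y|$. Hence $\dot y=\dot{\mathsf m}=0$. Then $\dot U$ is constant, and it vanishes at infinity.

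\emph{Case $\ell\ge2$.} Write $\mathsf g=ds^2+a(s)^2g_{S^2}$, and let primes denote $s$-derivatives. The static Einstein equations imply
\begin{equation}\label{E:STATIC}
\mathrm{Ric}(\mathsf g)=2\,dU\otimes dU-16\pi pe^{-2U}\mathsf g.
\end{equation}
Here $\dot U(0)=0$, so $p$ is a fixed function of $U$. There is a unique field $X=X_0(s)P_\ell\,\pa_s+X_1(s)\nabla_{S^2}P_\ell$ whose subtraction removes the traceless angular part and the mixed part of $\dot{\mathsf g}$. This is the Regge-Wheeler gauge. The first condition determines $X_1$ and the second determines $X_0$, and $|X|\le Cr\sup_{|x|=r}(|h|+r|\pa h|)$. What remains has the form
\[
\dot{\mathsf g}=2P_\ell\big(f\,ds^2+k\,a^2g_{S^2}\big),\qquad\dot U=\varphi P_\ell,\qquad|k|\le C\sup_{|x|=r}\big(|h|+r|\pa h|\big).
\]
Thus $k\to0$ at infinity. The function $k$ is gauge invariant, and $h(0)$ can be removed by a linear vector field. So $k\to0$ at the centre as well.

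We linearize~\eqref{E:STATIC}, at first in the sense of distributions. Its traceless angular part gives $f=0$. Now consider a metric $ds^2+e^{2\psi}g_{S^2}$ whose spheres have Gauss curvature $\mathcal K$. Its mixed Ricci components are $-d_{S^2}\psi'$, and the $ss$-component of its Einstein tensor is $\psi'^2-\mathcal K$. The corresponding equations are therefore
\[
k'=-2U'\varphi,\qquad\frac{2a'}ak'-\frac{\ell(\ell+1)-2}{a^2}k=2U'\varphi'+8\pi\,\pa_U\big(pe^{-2U}\big)\varphi.
\]
Since $U'>0$, we can eliminate $\varphi$ and obtain
\[
k''+b(s)k'=\frac{\ell(\ell+1)-2}{a^2}\,k,
\]
with $b$ continuous on $(0,\infty)$. The maximum principle gives $k=0$, and then $\varphi=0$. This proves~\eqref{E:PUREGAUGE}.

\emph{Step 4: $L$ is injective.} By~\eqref{E:DIVFREE}, $X$ solves the elliptic system $\dv_{g_\kappa}\Lie_Xg_\kappa=0$. Rescaled interior estimates give $\pa^jX=O(r^{1-\tau-j})$. Since $g_\kappa-g_M=O(1/r)$, it follows that
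\[
\Delta X+\nabla\dv X=O(r^{-2-\tau}).
\]
Cut $X$ off near the origin. By the fundamental solution of this system and Liouville's theorem, $X$ is a constant plus $O(r^{-\tau})$. The constant vanishes because $X$ is odd. Hence $h=O(r^{-1-\tau})$.

Integrating $h^{ab}(\Lie_Xg_\kappa)_{ab}$ over a large ball now leaves only a boundary term of size $O(r^{1-2\tau})$, which tends to zero. So $\int h^{ab}h_{ab}\,d\mu=0$. Since $h_{0i}=0$, the integrand is positive definite, and $h=0$.

\emph{Step 5: conclusion.} By Steps 2--4, $L$ is an isomorphism. The implicit function theorem solves~\eqref{E:RED} for all $(\Omega,g_1)$ near $(0,g_\kappa)$. For $\Omega\ne0$ choose $g_1$ smooth and within $|\Omega|$ of $g_\kappa$ in $C^2$. The resulting metrics $g_{\kappa,\Omega}$ tend to $g_\kappa$ in $C^1$.

Equation~\eqref{E:RED} is a quasilinear elliptic system with a H\"older continuous matter term. So $g_{\kappa,\Omega}$ is $C^2$, and it is smooth outside the support of the matter. Rescaled interior estimates give the decay in (S1). The function $y$ is $C^1$-close to the static one, whose radial derivative is negative for $r>0$. Hence $D=\{x\in\U:y>0\}$ is bounded by a radial graph on which $dy\ne0$. This gives (S2) and the connectedness of $D^e$. Finally, (S3) holds by Step 1.\hfill$\Box$

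\begin{thebibliography}{99}\small

\bibitem{AlIoKl} S. Alexakis, A. D. Ionescu, S. Klainerman, Hawking's local rigidity theorem without analyticity. \emph{Geom. Funct. Anal.} 20 (2010), 845--869.

\bibitem{An} N. Andersson, A new class of unstable modes of rotating relativistic stars. \emph{Astrophys. J.} 502 (1998), 708--713.

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem{Ch} S. Chandrasekhar, Solutions of two problems in the theory of gravitational radiation. \emph{Phys. Rev. Lett.} 24 (1970), 611--615.

\bibitem{ChLiWa} M. Cheng, Z. Lin, Y. Wang, Secular instability and the turning-point principle for rigidly rotating viscous stars. arXiv:2609.10098.

\bibitem{Co} N. Comins, On secular instabilities of rigidly rotating stars in general relativity I, II. \emph{Mon. Not. R. Astron. Soc.} 189 (1979), 233--272.

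\bibitem{CuPeVo} S. Cuccagna, D. Pelinovsky, V. Vougalter, Spectra of positive and negative energies in the linearized NLS problem. \emph{Comm. Pure Appl. Math.} 58 (2005), 1--29.

\bibitem{Fr} J. L. Friedman, Generic instability of rotating relativistic stars. \emph{Comm. Math. Phys.} 62 (1978), 247--278.

\bibitem{FrIpSo} J. L. Friedman, J. R. Ipser, R. D. Sorkin, Turning-point method for axisymmetric stability of rotating relativistic stars. \emph{Astrophys. J.} 325 (1988), 722--724.

\bibitem{FrMo} J. L. Friedman, S. M. Morsink, Axial instability of rotating relativistic stars. \emph{Astrophys. J.} 502 (1998), 714--720.

\bibitem{FrSc} J. L. Friedman, B. F. Schutz, Secular instability of rotating Newtonian stars. \emph{Astrophys. J.} 222 (1978), 281--296.

\bibitem{GaSh} Y. Gao, M. Shibata, Quasi-normal modes and instabilities of rotating relativistic stars. arXiv:2611.03986.

\bibitem{GrScWa} S. R. Green, J. S. Schiffrin, R. M. Wald, Dynamic and thermodynamic stability of relativistic, perfect fluid stars. \emph{Class. Quantum Grav.} 31 (2014), 035023.

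\bibitem{HaLi} M. Had\v zi\'c, Z. Lin, Turning point principle for relativistic stars. \emph{Comm. Math. Phys.} 387 (2021), 729--759.

\bibitem{HaLiRe} M. Had\v zi\'c, Z. Lin, G. Rein, Stability and instability of self-gravitating relativistic matter distributions. \emph{Arch. Ration. Mech. Anal.} 241 (2021), 1--89.

\bibitem{HaWi} R. O. Hansen, J. Winicour, Killing inequalities for relativistically rotating fluids. \emph{J. Math. Phys.} 16 (1975), 804--808.

\bibitem{Ha} J. B. Hartle, Slowly rotating relativistic stars. I. Equations of structure. \emph{Astrophys. J.} 150 (1967), 1005--1029.

\bibitem{He} U. Heilig, On the existence of rotating stars in general relativity. \emph{Comm. Math. Phys.} 166 (1995), 457--493.

\bibitem{IpLi} J. R. Ipser, L. Lindblom, On the pulsations of relativistic accretion disks and rotating stars: the Cowling approximation. \emph{Astrophys. J.} 389 (1992), 392--399.

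\bibitem{Ka} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient. \emph{Comm. Pure Appl. Math.} 12 (1959), 403--425.

\bibitem{LiWa} Z. Lin, Y. Wang, Stability of rotating gaseous stars. \emph{Comm. Math. Phys.} 402 (2023), 1725--1763.

\bibitem{LiZe} Z. Lin, C. Zeng, Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs. \emph{Mem. Amer. Math. Soc.} 275 (2022), no. 1347.

\bibitem{LiHi} L. Lindblom, W. A. Hiscock, On the stability of rotating stellar models in general relativity theory. \emph{Astrophys. J.} 267 (1983), 384--401.

\bibitem{LoMc} R. B. Lockhart, R. C. McOwen, On elliptic systems in $\R^n$. \emph{Acta Math.} 150 (1983), 125--135.

\bibitem{Ma} T. Makino, On slowly rotating axisymmetric solutions of the Einstein-Euler equations. arXiv:1705.07392.

\bibitem{MaReVe} M. Mars, B. Reina, R. Vera, Existence and uniqueness of compact rotating configurations in GR in second order perturbation theory. \emph{Adv. Theor. Math. Phys.} 26 (2022). See also the companion paper arXiv:2007.12548.

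\bibitem{Mo} G. Moschidis, A proof of Friedman's ergosphere instability for scalar waves. \emph{Comm. Math. Phys.} 358 (2018), 437--520.

\bibitem{Po} L. S. Pontryagin, Hermitian operators in spaces with indefinite metric. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 8 (1944), 243--280.

\bibitem{RaRe} T. Ramming, G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case: a simple proof for finite extension. \emph{SIAM J. Math. Anal.} 45 (2013), 900--914.

\bibitem{Sc} B. F. Schutz, Perfect fluids in general relativity: velocity potentials and a variational principle. \emph{Phys. Rev. D} 2 (1970), 2762--2773.

\end{thebibliography}

\end{document}
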